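\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Hb}{\overline{H}}

\begin{document}

\title[Bad primes of moduli of hyperelliptic and $d$-gonal curves]
{Primes of bad reduction of moduli of pointed hyperelliptic and $d$-gonal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

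\begin{abstract}
We prove that for $g\ge 3$ and $n$ large no variety birational to the moduli
space of $n$-pointed hyperelliptic curves of genus $g$ has good reduction at
$2$. This stays true if one allows generically finite covers, extensions of the
ground field, and Deligne--Mumford stacks. For $d$-gonal curves of large genus
the same happens exactly at the primes $p\le d$. The obstruction is the
cohomology modulo classes supported on uniruled subvarieties.
\end{abstract}

\maketitle

\section{Introduction}

We fix integers $g\ge 3$ and $2\le d\le (g+1)/2$. Let $M^d_g\subset M_g$ be
the closure of the locus of curves with a map of degree $d$ to $\P^1$, and let
$M^d_{g,n}$ be its preimage in $M_{g,n}$. The bound on $d$ means that
$M^d_g\ne M_g$, and $H_{g,n}=M^2_{g,n}$ is the moduli space of pointed
hyperelliptic curves. We call a prime $p$ \emph{good} for a variety $X$ over
$\Q$ if, for some finite extension $K$ of $\Q_p$, there is a smooth proper
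Deligne--Mumford stack over the ring of integers of $K$ whose generic fiber has
a dominant and generically finite rational map to $X_K$. Otherwise we call $p$
\emph{bad}. This depends only on the function field of $X$. In particular, when
$X$ is a moduli space, the stack is not required to carry a family of curves.

By Deligne, Mumford, and Knudsen (see \cite{DM}, \cite{Kn}) every prime is good
for $M_{g,n}$. Our subject is the same question for the loci $M^d_{g,n}$.
Fulton's theorem on the reduction of Hurwitz schemes in \cite{Ful} and the
theory of admissible covers in \cite{HM}, \cite{ACV} apply to the primes $p>d$,
and show that these primes are good. Likewise, the descriptions of the stack of
hyperelliptic curves by Arsie and Vistoli in \cite{AV}, and of its coarse space
by Gorchinskiy and Viviani in \cite{GV}, leave out the prime $2$, although this
stack is smooth over $\Z$ (see \cite{LL}). Proper models of Hurwitz spaces at
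the remaining primes were constructed and studied by Abramovich and Oort in
\cite{AO}, by Bouw and Wewers in \cite{BW}, and by Maugeais in \cite{Mau}.
Bergstr\"om found in \cite{Ber} that the point counts of $H_{g,n}$ behave
differently in characteristic $2$. These results concern particular models, and
leave open whether some other model is smooth and proper.

We show that for large $n$ there is no such model. In Theorem \ref{two} we
prove that \emph{the prime $2$ is bad for every $M^d_{g,n}$ with $n$ large}. In
Theorem \ref{odd} we prove that \emph{an odd prime $p\le d$ is bad as well if
$g\ge (p-1)^2+(d-1)^2+5$}. Thus $2$ is the only bad prime of $H_{g,n}$ for every
$g\ge 3$, and for $g$ large compared to $d$ the bad primes of $M^d_{g,n}$ are
exactly the primes $p\le d$, see Corollary \ref{main}. Marked points cannot be
dispensed with, since $H_g$ is rational. We do not settle the case of odd primes
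in smaller genus.

After some preparation in section \ref{aux}, we introduce the obstruction in
section \ref{comp}. It is classical that the part of the cohomology which
survives at the generic point is a birational invariant. We use a larger
invariant, the cohomology modulo the classes supported on uniruled subvarieties,
see Theorem \ref{invariance}. The idea that non-uniruled subvarieties persist in
all smooth models goes back to Abhyankar and to Matsusaka and Mumford \cite{MM}.
In sections \ref{sectwo} and \ref{secodd} we find the Galois representation of a
newform of level $p$ in this invariant. For $p=2$ it comes from a Siegel modular
form on a boundary divisor, and for odd $p$ from a modular curve in a boundary
stratum of codimension two. The main work is to show that these classes cannot
be moved to uniruled subvarieties.

\section{Auxiliary results on moduli of pointed curves}\label{aux}

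Given a prime $p$, we fix a prime $\ell\neq p$ and identifications
$\Qb\subset\Qb_p\cong\CC$. Geometric arguments take place over $\CC$. We write
$H^i(X)$ for rational cohomology, and regard it both as a mixed Hodge structure
and, after tensoring with $\Qb_\ell$, as a representation of an open subgroup of
the Galois group of a field of definition. A \emph{constituent} is an
irreducible subquotient. We normalize Hodge--Tate weights so that $\Q_\ell(-1)$
has weight $1$. A stack is called uniruled if its coarse space is.

For an irreducible closed subset $Z$ of $M_h$ (of $M_{1,1}$ if $h=1$), let $Z_m$
be its preimage in $M_{h,m}$. We need a variant of the fibered power theorem of
\cite{CHM} which is uniform in $Z$.

\begin{proposition}\label{power}
There is an integer $N=N(g)$ such that for all $1\le h\le g$, all $Z$ as above,
and all $m\ge N$, the variety $Z_m$ is not uniruled and its general point has no
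automorphisms.
\end{proposition}

\begin{proof}
Choose an even $\kappa\ge 6$ such that the Siegel cusp forms of weight $\kappa$
embed $A_h$ in a projective space. Put $r=\dim Z$ and $a=\kappa(r+1)$. By the
Torelli theorem there are cusp forms $F_0,\ldots,F_r$ of weight $\kappa$ which
define a generically finite map $Z\dashrightarrow\P^r$. Let $\mathbb{E}$ be the
Hodge bundle. On a smooth dense open part of the reduced stack over $Z$,
$$
\Theta=F_0^{r+1}\,d(F_1/F_0)\wedge\ldots\wedge d(F_r/F_0)
$$
is a non-zero $r$-form with values in
$(\det\mathbb{E})^{a}\subset\mathbb{E}^{\otimes ha}$. So it is a form of top
degree on the $ha$-th fiber power of the universal curve, which is birational
to $Z_{ha}$ (to $Z_{a+1}$ if $h=1$). Integrating
$\Theta\wedge\overline{\Theta}$ along the fibers, we get a constant times
$(\sum\|F_i\|^2)^{r+1}$ times the pull-back of the Fubini--Study volume form.
Cusp forms have bounded Petersson norm, so $\Theta$ is square integrable. Hence
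it is holomorphic on any smooth projective model, and this fiber power is not
uniruled.

Its general point has no automorphisms, since $ha>2h+2$. Adding marked points
gives a fibration whose base and general fibers are not uniruled, so the total
space is not uniruled either. Finally, $ha$ is bounded in terms of $g$.
\end{proof}

\begin{corollary}\label{horizontal}
Let $n>N$. In the $n$-th fiber power of the universal curve over $M^d_g$, no
prime divisor that dominates $M^d_g$ is uniruled.
\end{corollary}

\begin{proof}
One of the projections to the $(n-1)$-th fiber power is dominant and generically
finite on such a divisor.
\end{proof}

Put $b=2g+2d-2$. Let $B$ be the Hurwitz scheme of simply branched covers of
degree $d$ and genus $g$ with ordered branch points
$z_1,\ldots,z_b\in\mathbb{A}^1$, and let $\C\to B$ be the corresponding family
of curves. The $z_r$ are \'etale coordinates on $B$. The scheme $B$ is
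irreducible. Indeed, its quotient by $S_b$ is irreducible (see \cite{Ful}), and
the cubes of the standard generators of the braid group fix the monodromy
sequence $(12),\ldots,(12),(23),(23),\ldots,(d-1\;d),(d-1\;d)$ and generate a
group that surjects onto $S_b$.

The next lemma is an infinitesimal argument of the kind used by Nori in
\cite{Nor}. We state it for the degrees that will be needed.

\begin{lemma}\label{koszul}
Let $g\ge 4$ and $n\ge 16$. Let $\Omega$ be a closed regular $20$-form on the
$n$-th fiber power of $\C$ over a dense open subset of $B$, invariant under the
exchange of the first two factors. Then the contraction of $\Omega$ with
$\partial_1\wedge\ldots\wedge\partial_{16}$ is zero, where $\partial_j$ is a
vertical vector tangent to the $j$-th factor.
\end{lemma}

\begin{proof}
Take a general point of $B$, with curve $C$, and put $V=H^0(C,\omega_C)^*$. Let
$v_r\in V$ be the evaluation at the ramification point over $z_r$. These vectors
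span $V$ because $b>2g-2$. As $B$ is irreducible and $S_b$ acts on it, any $g$
of them form a basis. By Rauch's formula \cite{Rau}, the derivative of the
period map along $\partial/\partial z_r$ is a non-zero multiple of
$v_r\otimes v_r$. We scale $v_r$ so that this multiple is $1$.

Filter the forms on the fiber power by their degree in the $dz_r$. Suppose that
all terms of $\Omega$ have degree at least $s$. Then the part of degree $s$ is
well defined. For each set $I$ of $20-s$ factors it has a component
$\sum_{|J|=s}dz_J\otimes\eta_J$, where $\eta_J$ is a multilinear form on $V$
with arguments indexed by $I$. Since $\Omega$ is closed, the part of degree $s$
is closed for the Gauss--Manin connection. We pass to the graded pieces of the
Hodge filtration and use the K\"unneth decomposition. This gives, for each $I$,
each argument, and each $J'=\{r_0<\ldots<r_s\}$, the relation
\begin{equation}\label{higgs}
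\sum_{i=0}^s(-1)^i\,\eta_{J'-r_i}(\ldots,v_{r_i},\ldots)\,v_{r_i}=0 .
\end{equation}

If $s\le 4$ and $s<g$, the vectors $v_{r_i}$ are independent. So
$\eta_J(\ldots,v_r,\ldots)=0$ for all $r\notin J$. These $v_r$ span $V$, hence
$\eta_J=0$. Therefore all terms of $\Omega$ have degree at least $4$, and at
least $5$ if $g\ge 5$. It remains to show that the component with $s=4$ and
$I=\{1,\ldots,16\}$ vanishes when $g=4$.

In this case the only relation among $v_{r_0},\ldots,v_{r_4}$ is the one given
by Cramer's rule. Fix the last fourteen arguments, and for distinct
$r,r'\notin J$ put
$$
\varphi(r,r',J)=\eta_J(v_r,v_{r'},\ldots)/\det(v_j)_{j\in J}.
$$
By \eqref{higgs}, $\varphi$ does not change when we exchange $r$, or $r'$, with
an element of $J$. Three such exchanges give $\varphi(r,r',J)=\varphi(r',r,J)$.
On the other hand, the invariance of $\Omega$ means that $\eta_J$ is alternating
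in the first two arguments. So $\varphi=0$, and $\eta_J=0$.
\end{proof}

We now recall the facts about modular forms that we use. For the first one see
\cite{DelM}, \cite{Sch}, and \cite{Car}.

\begin{theorem}[Deligne, Scholl, Langlands--Carayol]\label{elliptic}
Let $f$ be a newform of weight $k+2>2$ on $\Gamma_0(p)$, and let $\rho_f$ be its
two-dimensional $\ell$-adic representation. It is irreducible and pure of weight
$k+1$, with Hodge--Tate weights $0$ and $k+1$. The inertia group at $p$ acts on
it through an infinite unipotent group. It is a constituent of $H^{k+1}$ of the
$k$-th Kuga--Sato variety over $X_1(p)$.
\end{theorem}

The Zariski closure of the image of $\rho_f$ therefore contains $SL_2$, so
$\rho_f$ stays irreducible on open subgroups. Classes supported on a divisor of
a smooth variety have positive Hodge--Tate weights. Hence a constituent $\rho_f$
of $H^{k+1}$ survives restriction to a dense open subset and, having weight
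$k+1$, occurs in every smooth projective model.

The second fact is a case of \cite[Conjecture 6.6]{BFG}, which was proved in
\cite[section 5]{Ros}; see also \cite[section 3.1]{BC}. We identify
$Sp_4(\Z/2\Z)$ with $S_6$ through the action on Weierstrass points.

\begin{theorem}[R\"osner]\label{siegel}
The space of Siegel cusp forms of degree $2$, weight $11$, and full level $2$
contains the standard $5$-dimensional representation of $S_6$. This subspace
consists of Saito--Kurokawa lifts of a newform $f$ of weight $20$ on
$\Gamma_0(2)$.
\end{theorem}

\begin{corollary}\label{tail}
Let $T$ be a smooth projective model of the moduli space of curves of genus $2$
with a Weierstrass point and $16$ marked points, chosen so that the exchange
$\sigma$ of the first two marked points acts on it. Then $\dim T=19$, and
$H^{19}(T)^\sigma$ has a constituent $\rho_f$ with $f$ a newform of weight $20$
on $\Gamma_0(2)$. In particular, $T$ is not uniruled.
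\end{corollary}

\begin{proof}
Put $\mathcal{A}=\mathcal{A}_2[2]/S_5$. It contains the stack of curves of genus
$2$ with a Weierstrass point as an open substack. Let $\V$ be the standard local
system, and let $\V_{8,8}\subset(\wedge^2\V)^{\otimes 8}$ be the summand of
highest weight. The standard representation of $S_6$ has an $S_5$-invariant
vector. By \cite[Chapter VI]{FC} the corresponding cusp form gives a non-zero
Hecke eigenspace in the inner cohomology $H^3_!(\mathcal{A},\V_{8,8})$, which is
pure of weight $19$.

By the congruence relation (see \cite[Chapter VII]{FC}, \cite{Tay}), for almost
all primes $q$ the Frobenius on this eigenspace is annihilated by the spinor
polynomial
$$
(x-q^9)(x-q^{10})(x^2-a_q(f)x+q^{19}).
$$
By purity it is annihilated by the last factor, so by \cite{BLR} the eigenspace
is a sum of copies of $\rho_f$. It remains to restrict to the locus of curves
and to apply the Leray spectral sequence to the $16$-th fiber power of the
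universal curve. Note that the exchange of the factors of $C\times C$ acts
trivially on $\wedge^2H^1(C)\subset H^2(C\times C)$.
\end{proof}

\section{Comparison between the cohomology of a variety and of its
alterations}\label{comp}

In this section $X$ is an irreducible smooth separated Deligne--Mumford stack
over a number field, with quasi-projective coarse space. The weights of $H^i(X)$
are at least $i$, and $W_iH^i(X)$ is its pure part.

\begin{definition}
Let $U^i(X)\subset W_iH^i(X)$ be the space of classes that vanish on $X-Z$ for
some proper closed subset $Z\subset X_{\CC}$ all of whose components are
uniruled. Put $\Hb^i(X)=W_iH^i(X)/U^i(X)$.
\end{definition}

One subset $Z$ serves for all classes in $U^i(X)$. Spreading it out and
specializing, we may assume that it is defined over a number field. So $U^i(X)$
is a Hodge substructure and also a Galois subrepresentation. By
\cite[8.2]{DelH} it is the sum of the images of the Gysin maps
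\begin{equation}\label{gysin}
W_{i-2c}H^{i-2c}(\widetilde{Z}_\alpha)(-c)\longrightarrow H^i(X),
\end{equation}
where $\widetilde{Z}_\alpha$ is a resolution of a component $Z_\alpha$ of $Z$
and $c$ is its codimension. In particular, the part of $U^i(X)$ of type
$(i-c,c)$ comes from components of codimension at most $c$, and those of
codimension exactly $c$ contribute only classes of holomorphic forms.

\begin{theorem}\label{invariance}
Let $Y$ be a smooth proper Deligne--Mumford stack over a finite extension $K$ of
$\Q_p$, with a dominant and generically finite rational map to the coarse space
of $X$. After a finite extension of $K$, the Galois representation $\Hb^i(X)$ is
a subquotient of $H^i(Y)$.
\end{theorem}

\begin{proof}
We may assume $Y$ geometrically irreducible. We replace $X$ and $Y$ by their
coarse spaces, which have quotient singularities and the same rational
cohomology. Let $\overline{X}$ be a projective compactification of $X$, and let
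$G\subset Y\times\overline{X}$ be the closure of the graph, with projections
$u:G\to Y$ and $v:G\to\overline{X}$. Let $F\subset G$ be the union of the fibers
of $u$ of positive dimension. It is a proper closed subset, and $u$ is an open
embedding outside it.

Since $Y$ has quotient singularities, the fibers of $u$ are rationally chain
connected by \cite{HMc}. The map $v$ embeds them in $\overline{X}$. So $Z=v(F)$
is a proper closed subset which is a union of rational curves, and all its
components are uniruled.

The set $Y^0=v^{-1}(X-Z)$ is open in $Y$, and it is proper and generically
finite over $X-Z$. Both spaces are rational homology manifolds, so
$H^i(X-Z)\to H^i(Y^0)$ is injective. Moreover, $W_iH^i(Y^0)$ is the image of
$H^i(Y)$. Hence the image of $W_iH^i(X)$ in $H^i(X-Z)$ is a subquotient of
$H^i(Y)$. This image surjects onto $\Hb^i(X)$.
\end{proof}

\begin{corollary}\label{criterion}
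Let $X_0$ be a variety over $\Q$ which is birational to the coarse space of $X$
over $\Qb$. Let $f$ be a newform of weight $w+1>2$ on $\Gamma_0(p)$.
\begin{itemize}
\item[(i)] If a Tate twist of $\rho_f$ is a constituent of some $\Hb^i(X)$, then
$p$ is bad for $X_0$.
\item[(ii)] Let $\Sigma\subset X$ be a smooth closed substack of codimension $c$
with a morphism to a smooth projective variety $T$, all over a number field. Let
$H$ be $H^w(T)$, or its invariant part under an involution of $T$, and let
$$
\gamma:H\to H^w(\Sigma)\to H^{w+2c}(X)(c)
$$
be the pull-back followed by the Gysin map. Suppose that $\rho_f$ is a
constituent of $H$, and that $\gamma(\omega)\notin U^{w+2c}(X)\otimes\CC$ for
every non-zero $\omega\in H^{w,0}$. Then $p$ is bad for $X_0$.
\end{itemize}
\end{corollary}

\begin{proof}
The cohomology of the generic fiber of a smooth proper Deligne--Mumford stack
over the integers of $K$ is unramified (see \cite[Proposition 3.1]{BE}, whose
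proof applies to any $K$). Open subgroups of the inertia group act non-trivially
on $\rho_f$. So (i) follows from Theorem \ref{invariance}.

In (ii), the kernel of $H\to\Hb^{w+2c}(X)(c)$ has no part of type $(w,0)$ or
$(0,w)$. It is the kernel of a composition of pull-back and Gysin maps defined
over a number field. By the comparison theorem \cite{Fal}, it does not have the
Hodge--Tate weight $0$. Hence $\rho_f$ is a constituent of the image, and (i)
applies.
\end{proof}

\begin{remark}
The proof gives more than the absence of smooth models: in the situation of
Corollary \ref{criterion}, the inertia group at $p$ has infinite image on the
cohomology of every $Y$ as in Theorem \ref{invariance}.
\end{remark}

\section{Explicit ramified classes at the prime $2$}\label{sectwo}

In this section $T$, $\sigma$, and $f$ are as in Corollary \ref{tail}, and
$n\ge N+16$. Consider the stable curves $C_1\cup C_2$ of the following kind. The
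curve $C_1$ has genus $2$ and carries the first $16$ marked points. The curve
$C_2$ is a simply branched cover of $\P^1$ of degree $d$ and genus $g-2$, and
carries the other marked points. A Weierstrass point of $C_1$ is glued to a
ramification point $q$ of $C_2$.

\begin{lemma}\label{divisor}
The closure of the locus of these curves is a prime divisor in the closure of
$M^d_{g,n}$ in $\overline{M}_{g,n}$. It is not uniruled.
\end{lemma}

\begin{proof}
We add $d-2$ trivial sheets to the hyperelliptic map of $C_1$ and glue the
result to the map of $C_2$. This is an admissible cover, so by \cite{HM} the
curve lies in the closure of $M^d_{g,n}$.

The pairs consisting of a cover $C_2\to\P^1$, up to $PGL_2$, and a ramification
point form an irreducible variety of dimension $2g+2d-9$. We claim that its map
to $M_{g-2,1}$ is generically finite. For $g=3$ this is clear. Recall that for
$h\ge 2$ the curves of genus $h$ with a map of degree $d$ to $\P^1$ depend on
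$\min(3h-3,2h+2d-5)$ moduli (see \cite{AC}). This proves the claim for
$2d\le g$. If $2d=g+1>4$, a general curve of genus $g-2$ has a one-dimensional
family of pencils of degree $d$, and we have to show that their ramification
points move. If they did not, the square of the line bundle $A$ of the pencil
would be constant along a component of the family, and so would $A$. This is
impossible, because the Wronskian map on the Grassmannian of pencils in $|A|$
is finite.

Let $R\subset M_{g-2,1}$ be the image. Since $3+\dim R=\dim M^d_g-1$, our locus
is a prime divisor. It is birational to the product of $T$ and the preimage of
$R$ in $M_{g-2,n-15}$. The second factor is either generically finite over a
variety $Z_{n-16}$, or dense in $M_{g-2,n-15}$. Neither factor is uniruled, by
Corollary \ref{tail} and Proposition \ref{power}.
\end{proof}

\begin{theorem}\label{two}
Let $g\ge 3$ and $2\le d\le (g+1)/2$. For $n\ge N(g)+16$ the prime $2$ is bad
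for $M^d_{g,n}$.
\end{theorem}

\begin{proof}
Suppose first that $g\ge 4$. Let $X$ be the normalization of the closure of
$M^d_{g,n}$ in $\overline{M}_{g,n}$, and let $D\subset X$ be a prime divisor
over the divisor of Lemma \ref{divisor}. Removing from $X$ a closed subset of
codimension at least two, we may assume that $X$ and $D$ are smooth and that
$D\to T$ is a morphism. We verify the condition of Corollary
\ref{criterion}(ii) for $\Sigma=D$ and $H=H^{19}(T)^\sigma$.

Let $\omega\ne 0$ be a $\sigma$-invariant holomorphic $19$-form on $T$. Suppose
that $\gamma(\omega)$ vanishes on $X'=X-Z$, where the components of $Z$ are
uniruled. By Lemma \ref{divisor}, $D'=D\cap X'$ is not empty. The sequence
$$
H^{20}(X'-D')\stackrel{\rm Res}{\longrightarrow}H^{19}(D')(-1)
\longrightarrow H^{21}(X')
$$
is exact and strictly compatible with the Hodge filtration. So $\omega$ is the
residue of an element of $F^{20}H^{20}(X'-D')$. By \cite[3.2]{DelH} this element
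is a closed regular $20$-form $\Omega$ on $X'-D'$, with a logarithmic pole along
$D$ whose residue is the form $\omega$.

The other polar divisors of $\Omega$ in $X$ are uniruled. Consider $\Omega$ as a
rational form on the $n$-th fiber power of the universal curve over $M^d_g$.
Over the generic point of $M^d_g$, the coarse space of this fiber power is
isomorphic to an open subset of $X$ outside codimension two. By Corollary
\ref{horizontal}, no polar divisor of $\Omega$ on the fiber power dominates
$M^d_g$. Hence the pull-back of $\Omega'=\Omega+\sigma^*\Omega$ to the fiber
power of $\C\to B$ is regular over a dense open subset of $B$. By Lemma
\ref{koszul}, the contraction of $\Omega'$ with
$\partial_1\wedge\ldots\wedge\partial_{16}$ is zero.

Near a general point of $D$, up to a finite cover, $X$ is the product of a
polydisc parameterizing the unpointed curve and of $n$ discs in which the marked
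points move. The divisor $D$ is pulled back from the polydisc. So the
contraction of ${\rm Res}_D\,\Omega'=2\omega$ with
$\partial_1\wedge\ldots\wedge\partial_{16}$ is zero as well. This is absurd,
since $\omega$ is a non-zero form of top degree on $T$ and $D\to T$ is dominant.

Now suppose that $g=3$, so that $d=2$. Take the preimage in $\Mb_{3,n}$ of the
stack of stable hyperelliptic curves. Remove all its boundary divisors except
the divisor $D$ of Lemma \ref{divisor} and the divisor $\Xi$ whose general
member is irreducible, and call the result $X$. The nodes of the underlying
unpointed stable curves are fixed by the hyperelliptic involution. So they can
be smoothed independently inside the hyperelliptic locus, and $X$ and $D$ are
smooth. Let $T^0\subset T$ be a dense open subset parameterizing smooth pointed
curves. We also remove from $X$ the points of $D$ that do not lie over $T^0$.

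Let $\Gamma$ be a complete modular curve of large full level. Distinct torsion
sections give a map $\Gamma\to\Mb_{1,n-15}$ which avoids the curves with
rational tails. Gluing gives a map $T^0\times\Gamma\to D$. The normal bundle of
$D$ has degree $-e<0$ on $\Gamma$, where $e$ is the degree of the Hodge bundle.
For $m\in H^{19}(T)$, the pull-back of $\gamma(m)$ to $T^0\times\Gamma$ has
integral $-e\cdot m|_{T^0}$ along $\Gamma$. Therefore $\rho_f(-1)$ is a
constituent of $W_{21}H^{21}(X)$.

By Corollary \ref{criterion}(i), it is enough to show that $\rho_f(-1)$ is not a
constituent of $U^{21}(X)$. Suppose that it is. It has the Hodge--Tate weight
$1$, so in \eqref{gysin} it comes from a uniruled divisor. By Proposition
\ref{power}, Corollary \ref{horizontal}, and Lemma \ref{divisor}, this divisor
can only be $\Xi$. A general point of $\Xi$ is a pointed curve of genus $2$ with
two conjugate points identified, so $\Xi$ is birational to a conic bundle over
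$M_{2,n}$. All holomorphic forms on a smooth projective model of $\Xi$ therefore
come from $M_{2,n}$. As $\rho_f$ has the Hodge--Tate weight $0$, it is a
constituent of $H^{19}(\Mb_{2,n})$. But this representation is unramified at
$2$, since $\Mb_{2,n}$ is smooth and proper over $\Z$.
\end{proof}

\begin{remark}
For $d=2$ and $g\ge 4$ we used the bound on $n$ only to know that $H_{g,n-1}$
and $H_{g-2,n-16}$ are not uniruled. By \cite[Theorem 1.1]{BM}, the variety
$H_{h,m}$ has positive Kodaira dimension for $m\ge 4h+6$. So in this case the
theorem holds for all $n\ge 4g+14$.
\end{remark}

\section{Explicit ramified classes at odd primes}\label{secodd}

\begin{theorem}\label{odd}
Let $p\le d$ be an odd prime and let $g\ge (p-1)^2+(d-1)^2+5$. For all
sufficiently large $n$ the prime $p$ is bad for $M^d_{g,n}$.
\end{theorem}

The proof uses chains of elliptic curves joined at torsion points, as in the
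theory of limit linear series of Eisenbud and Harris. We begin with the
construction.

Let $\mathcal{B}$ be the stack of simply branched twisted admissible covers of
degree $d$ and genus $g$, with rational target and unordered branch points (see
\cite{ACV}). It is smooth and proper. Its boundary has normal crossings, with
one branch for each node of the target. The normal bundle of a branch has class
a positive rational multiple of $-\psi-\psi'$, where $\psi$ and $\psi'$ are the
cotangent classes of the target at that node.

We shall use the following consequence of the Castelnuovo--Severi inequality.
\begin{itemize}
\item[$(*)$] If a curve of genus greater than $(m-1)^2$ has a map of degree $m$
to $\P^1$ with monodromy group $S_m$, then it has no other map of degree $m$ to
$\P^1$, up to $PGL_2$.
\end{itemize}
In particular, $\mathcal{B}$ is birational to $M^d_g$.

Choose an even $k\ge N+2$ such that there is a newform $f$ of weight $k+2$ on
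$\Gamma_0(p)$; any large even $k$ will do. Let $n\ge k+2(N+2)$ and put $w=k+1$.
Let $T$ be the $k$-th Kuga--Sato variety over $X_1(p)$. Its general point is a
curve $E$ of genus one with two points $q,q'$ whose difference has order $p$,
and with $k$ marked points. A function with divisor $pq-pq'$ makes $E$ a cover
of $\P^1$ of degree $p$, totally ramified over $0$ and $\infty$. For general $E$
there are two further distinct simple branch points, since covers with three
branch points are rigid. We call such a cover an \emph{elliptic link}.

Over a chain of five lines we place, in this order, curves
$$
C_L,\quad E_1,\quad E,\quad E_2,\quad C_R .
$$
Here $E_1$, $E$, $E_2$ are elliptic links. The curve $C_L$ has degree $p$ and
genus $(p-1)^2+1$, and is totally ramified over the node. The curve $C_R$ has
degree $d$ and genus $g-4-(p-1)^2>(d-1)^2$, and has ramification
$(p,1,\ldots,1)$ over the node. Both are connected and otherwise simply
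branched, so their monodromy groups are $S_p$ and $S_d$. We glue consecutive
curves at the points of ramification $p$ and add $d-p$ trivial sheets over the
first four lines. This is a point of $\mathcal{B}$. We put the first $k$ marked
points on $E$, the next $N+2$ on $C_L$, and the rest on $C_R$.

Now keep the pointed covers $C_L$ and $C_R$ fixed. Let the pointed curve $E$
vary in a dense open subset of $T$, and let $E_1$ and $E_2$ vary in the complete
one-dimensional family of admissible covers whose general member is an elliptic
link. After passing to a finite cover of each factor, gluing gives a family of
pointed twisted covers over
$$
S=\Gamma_1\times T'\times\Gamma_2 .
$$
Here $\Gamma_1$, $\Gamma_2$ are smooth projective curves, and $T'$ is a smooth
variety, dominant and generically finite over $T$. Along $\Gamma_i$ the link
degenerates in two ways.
\begin{itemize}
\item[1)] Its line breaks into two lines separating $0$ from $\infty$, each with
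one simple branch point. Over them lie two rational curves of degree $p$. They
meet at two points with ramification indices $a$ and $p-a$, which are distinct
because $p$ is odd.
\item[2)] The two simple branch points move to a new line. We call this line a
\emph{tail}, and the node where it is attached a \emph{tail node}.
\end{itemize}
All other nodes of the target are called \emph{chain nodes}.

Consider the $n$-th fiber power of the smooth locus of the universal source
curve over $\mathcal{B}$. Let $X$ be its open substack formed by the topological
types which arise from those occurring over $S$ by smoothing nodes of the
target. It is smooth and birational to $M^d_{g,n}$, and we have a morphism
$S\to X$. A chain node is singled out by the number of branch points that it
separates from the last marked point. So the chain nodes define smooth divisors
in $X$, meeting transversally.

Let $\delta_1,\delta_2,\delta_3,\delta_4$ be the divisors given by the four
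nodes of the original chain. Let $\Sigma_1$, $\Sigma$, $\Sigma_2$ be the
components of $\delta_1\cap\delta_2$, $\delta_2\cap\delta_3$,
$\delta_3\cap\delta_4$ which contain the image of $S$. Removing from $X$ the
points of $\Sigma$ over a proper closed subset of $T$, and shrinking $T'$
accordingly, we may assume that the middle curve defines a morphism
$\Sigma\to T$.

\begin{lemma}\label{avoid}
Let $Z\subset X$ be an integral closed substack of codimension one or two which
meets the image of $S$. If $Z$ is uniruled, then it is $\Sigma_1$ or $\Sigma_2$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is uniruled and different from $\Sigma_1$, $\Sigma_2$. Its
general point is a cover whose target has at most two nodes, and it specializes
to a cover in the family $S$. Over each line of the target other than a tail
there is exactly one component which is not a trivial sheet. If the
specialization of this component contains $C_L$ or $C_R$, we call it an
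\emph{end component}. An end component has degree $m\in\{p,d\}$, monodromy
$S_m$, and genus greater than $(m-1)^2$.

Consider a non-rational component whose specialization contains none of $C_L$,
$E$, $C_R$. It must specialize to the whole of $E_1$ or of $E_2$, which forces
$Z=\Sigma_1$ or $Z=\Sigma_2$. So there is no such component. Thus every
non-rational component carries at least $N+2$ marked points, and all marked
points lie on non-rational components.

As $Z$ has codimension at most two, after forgetting at most two marked points
the remaining ones move freely on the fibers of $Z$ over $\mathcal{B}$. So each
non-rational component, with its remaining marked points, defines a dominant
rational map from $Z$ to one of the varieties of Proposition \ref{power}. Let
$L$ be a general member of a covering family of rational curves on the coarse
space of $Z$. All these maps contract $L$. Hence along $L$ the non-rational
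components are constant, and they are rigidified by their marked points. Any
point on one of them which is determined by the point of $L$ is then constant,
since $L$ is rational. This applies to the forgotten marked points. It remains
to show that the cover is constant along $L$, which will be a contradiction.

By $(*)$ the maps on the end components are constant. A node of the target over
which an end component is ramified is then constant too, being one of its branch
points. This includes the chain nodes adjacent to an end component, as $p\ge 3$.

Suppose that there are two chain nodes. Then there is no tail. If the middle
component is rational, its line has three special points and it has no moduli.
Otherwise its map is determined up to a scalar by its zeros and poles, which are
the points over the two nodes. The two nodes are distinguished by the marked
points, and the points over each of them by their ramification indices, $p$ or
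$a\ne p-a$. So the zeros and poles are constant, and so is the cover.

Suppose that there is at most one chain node. Then the only remaining parameters
are the positions of the tail nodes over which the cover is unramified. Such a
tail joins two points in a fiber of an end component $C$. Let $P$ be the smooth
projective model of the curve of unordered pairs of distinct points in a fiber
of $C\to\P^1$. It is irreducible, and its genus is at least that of $C$, because
for $m\ge 3$ the permutation representation of $S_m$ on pairs contains the
standard representation. If there is one such tail, it gives a map $L\to P$,
which is constant. If there are two, then $Z$ is a component of a boundary
stratum of codimension two. We get a map $L\to{\rm Sym}^2P$ whose image contains
a general point. This map is constant, since $P$ has genus at least two and so
${\rm Sym}^2P$ is not uniruled.
\end{proof}

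\begin{proof}[Proof of Theorem \ref{odd}]
By Theorem \ref{elliptic}, $\rho_f$ is a constituent of $H^w(T)$. We apply
Corollary \ref{criterion}(ii) to $\Sigma\to T$, with $c=2$. Let
$$
\Phi:H^{w+4}(X)\to H^{w+4}(S)\to H^w(T')(-2)
$$
be the pull-back followed by integration along $\Gamma_1\times\Gamma_2$.

By the description of the normal bundles, the classes of $\delta_1$ and
$\delta_2$ on $S$ are sums of pull-backs from $\Gamma_1$ and $T'$. Their degrees
on $\Gamma_1$ are negative, because the four special points on the line of $E_1$
vary in moduli. The same holds for $\delta_3$, $\delta_4$ and $\Gamma_2$. For a
non-zero holomorphic $w$-form $\omega$ on $T$, the class $\gamma(\omega)$ pulls
back to $\omega\cdot\delta_2\cdot\delta_3$ on $S$. Hence
$$
\Phi(\gamma(\omega))=(\delta_2\cdot\Gamma_1)(\delta_3\cdot\Gamma_2)\,
\omega|_{T'}\ne 0 .
$$

The class $\gamma(\omega)$ has type $(w+2,2)$ in $H^{w+4}(X)$. So it is enough
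to show that $\Phi$ vanishes on the part of $U^{w+4}(X)$ of this type. By
\eqref{gysin}, this part comes from uniruled substacks of codimension one or
two. Those which do not meet the image of $S$ contribute nothing to $\Phi$. By
Lemma \ref{avoid} we are left with the Gysin images of classes
$\eta\in F^wH^w(\Sigma_i)$, and by symmetry we may take $i=1$. Such an image
pulls back to $\eta\cdot\delta_1\cdot\delta_2$ on $S$. The class
$\delta_1\cdot\delta_2$ comes from $\Gamma_1\times T'$, and the integral of
$\eta$ along $\Gamma_2$ lies in $F^{w-1}H^{w-2}(\Gamma_1\times T')=0$. So $\Phi$
vanishes on these classes too.
\end{proof}

\begin{corollary}\label{main}
Suppose that $d=2$ and $g\ge 3$, or that $d\ge 3$ and $g\ge 2(d-1)^2+5$. For all
sufficiently large $n$, a prime $p$ is good for $M^d_{g,n}$ if and only if
$p>d$.
\end{corollary}

\begin{proof}
The primes $p\le d$ are bad by Theorems \ref{two} and \ref{odd}. For the
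converse, consider twisted admissible covers with $n$ additional marked points
on the target and a chosen point over each of them. By \cite{ACV} they form a
smooth proper Deligne--Mumford stack over $\Z[1/d!]$. By $(*)$ its generic fiber
is birational to $M^d_{g,n}$.
\end{proof}

\begin{remark}
The bounds on $g$ and $d$ in Theorem \ref{two} are sharp. For $g=2$, or for
$d>(g+1)/2$, every curve of genus $g$ has a map of degree at most $d$ to $\P^1$.
The locus in question is then $M_{g,n}$, for which all primes are good.
\end{remark}

\end{document}
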